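# Polynomial Weisfeiler–Leman dimension and exact isomorphism LPs for graphs with an excluded minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if G has no K_h minor, then level h^{O(1)} of the Sherali–Adams hierarchy projects exactly onto the convex hull of the isomorphisms from G to any graph H. In particular, K_h-minor-free graphs have Weisfeiler–Leman dimension polynomial in h. It also follows that minimum-cost and list-restricted isomorphism are solvable in polynomial time on every class that excludes a minor. The proof does not use the graph minor structure theorem.

## 1. Results

Hoàng, McGoff, Nobel, Xiang and Yi [HMNXY] ask when a linear program of graph joinings *detects* isomorphism, and when it *identifies* isomorphism, meaning that its extreme points are exactly the isomorphisms. They prove both for weighted trees, for sufficiently informative labellings, and for certain gluings. With degree labels their program fails already on regular graphs. We show that a polynomial-size strengthening has both properties on every class with an excluded minor.

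A *weighted labelled graph* G has a vertex set U, a symmetric function α on U×U, and vertex labels. Its underlying simple graph joins u≠u′ when α(u,u′)≠0. Let H be another such graph, on V. A set σ⊆U×V is a *partial isomorphism* if it is an injective partial map that preserves labels and all weights, including zero weights. Write σ+uv for σ∪{(u,v)}.

The Sherali–Adams system L_k(G,H) has a variable x_σ≥0 for each σ⊆U×V with |σ|≤k. Its constraints are:

- x_∅=1, and x_σ=0 unless σ is a partial isomorphism;
- for |σ|<k, we have Σ_v x_{σ+uv}=x_σ for each u, and Σ_u x_{σ+uv}=x_σ for each v.

**Theorem 1.** There is a polynomial k=k(h) with the following property. Let G be a weighted labelled graph with no K_h minor, and let H be arbitrary. For every solution x of L_k(G,H) there is a random isomorphism f:G→H such that

Pr[e⊆f] = x_e

for every map e whose domain is a vertex or an edge of G.

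**Corollary 2.**

(a) The maximum Weisfeiler–Leman (WL) dimension of K_h-minor-free graphs is at most h^{O(1)} and at least Ω(h²).

(b) For G and H as in Theorem 1, the joinings γ((u,v),(u′,v′))=α(u,u′)x_{uv+u′v′} obtained from L_k form exactly the convex hull of the joinings induced by isomorphisms. Thus they detect and identify isomorphism.

(c) For arbitrary costs of mapping vertices to vertices and edges to edges, a minimum-cost isomorphism between n-vertex K_h-minor-free graphs can be found by linear programs of size n^{poly(h)}. This includes list-restricted isomorphism.

(d) Let 𝒞 be a class closed under topological minors. The isomorphism polytopes of vertex-labelled graphs from 𝒞 have polynomial-size extended formulations if and only if 𝒞 excludes some K_h as a minor.

Here the isomorphism polytope is the convex hull of the permutation matrices of the isomorphisms. The degree of k(h) is large, and we have not optimized it.

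### Previous work

Grohe [G] proved, through a book-length definable structure theory, that K_h-minor-free graphs have bounded WL dimension. Good bounds were known in special cases: t for treewidth t [KN], 4g+3 for Euler genus g [GK], and 2 for planar graphs [GMRV]. For excluded K_h, Grohe and Kiefer [GK, §7] wrote that even an exponential bound "would be major progress". We know of no earlier bound of that kind.

Exactness of the polytope is a stronger property than bounded WL dimension. Tinhofer [Ti] proved it for the basic relaxation on trees and cycles. Arvind, Köbler, Rattan and Verbitsky [AKRV] proved it for all graphs identified by colour refinement. Klavík, Knop and Zeman [KKZ] solved list-restricted isomorphism for bounded genus and bounded treewidth, and left excluded minors open.

Our main step is a rigidity theorem, Theorem 13. Lokshtanov, Pilipczuk, Pilipczuk and Saurabh [LPPS] proved a related rigidity theorem for automorphisms of highly connected minor-free graphs. Ours concerns all equitable partitions and has polynomial bounds. The idea of building minors from disjoint trees through large colour classes comes from Grohe, Neuen and Wiebking [GNW].

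### Outline

In the quotient of a graph by an equitable partition, two paths can cross through non-singleton classes and still lift to disjoint paths. Enough such crossings give a K_h minor. In Sections 2–6 we use this to show that, after individualizing poly(h) vertices, the vertices not fixed by colour refinement have small balanced separators within a given highly connected region. Section 7 turns this into a strategy in a cops-and-robber game. Section 8 rounds the LP along that strategy.

Throughout, h≥3, and "poly" denotes a sufficiently large polynomial with absolute coefficients. Graphs are simple and unlabelled in Sections 2–7.

## 2. Havens and grids

A set *separates* A from B if it meets every A–B path. A *separation* (A,B) of a graph F has A∪B=V(F) and no edge between A∖B and B∖A. Its order is |A∩B|.

An *n-grid* in F is a minor model of the n×n grid whose branch sets are trees. Its rows and columns are the corresponding unions of branch sets. If |S|<n, all rows and columns that miss S lie in one component of F−S, the *main component*. A subgrid of size greater than |S| has the same main component. A grid is *rooted at Z* if the vertices of Z lie in distinct branch sets of its top row.

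An *r-wall* is a subdivision of the elementary hexagonal r-wall. Its *segments* are the paths that replace edges. Walls are subcubic, so a graph with a poly(r)-grid has an r-wall as a subgraph.

We use five published results.

**(T1)** [Th] Average degree d=poly(h) forces a K_h minor.

**(T2)** [CC] Treewidth poly(n) forces an n-grid.

**(T3)** [MSW, 2.1] Let |Z|=j≤g, and let Γ be a grid of size at least (j+1)(g+2j). Suppose no separation (A,B) of order less than j has Z⊆A and a row of Γ in B. Then some g-subgrid can be rooted at Z by choosing a side as its top and enlarging only the top branch sets.

**(T4)** (Flat wall theorem [KTW].) There is ν=poly(h) such that the following holds. If G has no K_h minor, then for every poly(h,r)-wall in G there are a set A of at most ν vertices and an r-subwall W₀, disjoint from A, that is flat in G−A. We use only one consequence of flatness. Let C be the outer cycle of W₀. The *compass* is the subgraph induced by C and the components of G−A−C that meet W₀. Then the compass has no two disjoint paths joining diagonally opposite corners of W₀.

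**(T5)** (Confluent flows [CKLRSV].) Suppose supplies in a digraph can be routed fractionally to t sinks with at most μ passing through each vertex. Then they can be routed along disjoint in-trees rooted at the sinks, with at most μ(1+ln t) reaching each sink.

A *θ-haven* β assigns to each S with |S|≤θ a component β(S) of F−S, such that β(S′)⊆β(S) whenever S⊆S′. If for each such S some component contains more than half of a set W, these components form the *majority θ-haven* of W. Grouping components gives the following fact.

(∗) If |W|≥2 and no component of F−S contains more than half of W, then W splits into two parts of size at least |W|/3 that are separated by S.

A set Z with |Z|≤θ/2 is *free* for β if it meets β(S) whenever |S|<|Z|. The next three lemmas are versions of standard facts about tangles [RS, MSW].

**Lemma 3.** Let Z be free.

(a) For |S|≤θ, at most |S| vertices of Z lie outside β(S).

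(b) If |Z|+1≤θ/2, there is S with |S|≤|Z| and Z∩β(S)=∅ such that Z∪{v} is free for every v∈β(S).

In particular, there are free sets of every size up to θ/2.

*Proof.* (a) Otherwise the set S∪(Z∩β(S)) contradicts freeness.

(b) Put j=|Z|. Among sets S with |S|≤j and Z∩β(S)=∅, such as Z itself, choose one with B=β(S) minimal. Let v∈B, and suppose that |S′|≤j and B′=β(S′) misses Z∪{v}.

Both B∩B′ and B∪B′ contain β(S∪S′) and have their neighbourhoods in S∪S′. Hence β(N(B∩B′))⊆B∩B′ and β(N(B∪B′))⊆B∪B′. Freeness gives |N(B∪B′)|≥j. Submodularity of |N(·)| then gives |N(B∩B′)|≤j. Since v∉B′, this contradicts the minimality of B. ∎

**Lemma 4.** Let Γ be a poly(g)-grid and Z a vertex set. Let (A,B) have minimum order among separations with Z⊆A and a row of Γ in B. If this order is at most g, then some g-subgrid of Γ can be rooted at A∩B inside F[B], enlarging only top branch sets.

*Proof.* Every column missing A∩B lies in B∖A. So B∖A contains a subgrid Γ′ large enough for (T3).

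Suppose a separation (A′,B′) of F[B] of order less than |A∩B| has A∩B⊆A′ and a row of Γ′ in B′. Then (A∪A′,B′) is a separation of F of the same order. Its second side contains a column of Γ missing the separator, and hence a row of Γ. This contradicts minimality. So (T3) applies to Γ′ in F[B]. ∎

A haven *controls* an n-grid if β(S) is the main component whenever |S|<n.

**Lemma 5.** Every poly(n)-haven controls an n-grid. Moreover, for each of its free sets Z with |Z|≤n there is an n-grid rooted at Z.

*Proof.* Take a free set Z₀ of size m=poly(n). By Lemma 3(a) and Menger's theorem, Z₀ is *well-linked*: any two of its j-subsets are joined by j disjoint paths. Let F′ be an edge-minimal spanning subgraph in which Z₀ is well-linked. By (∗), F′ has treewidth at least m/3−1. So it has a grid Γ of any polynomial size we need.

Suppose that a minimum separation (A,B) of F′ with Z₀⊆A and a row of Γ in B has order less than 2n. Lemma 4 gives a 2n-grid in F′[B] rooted at A∩B. In this grid, any two disjoint sets of roots of equal size can be joined by disjoint paths avoiding the other roots, by pairing them without crossings. So the parts of any linkage that enter B∖A can be rerouted through this grid.

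Hence Z₀ stays well-linked when all other edges inside B∖A are deleted. There is such an edge, because B∖A contains a much larger subgrid of Γ, which has more independent cycles. This contradicts the choice of F′.

Now let |S|<n. If a row of Γ missed both S and β(S), then S∪(Z₀∖β(S)) would separate it from Z₀. This set has fewer than 2n vertices, which we have excluded. So every n-subgrid of Γ is controlled.

For the last statement, take a controlled poly(n)-grid. Since Z is free, (Z,V(F)) is a minimum separation as in Lemma 4. ∎

We obtain clique minors as follows. An *arch* over a grid is a family of h disjoint paths that have only their ends in the grid. The ends lie in distinct top branch sets, in the order

x₁, …, x_h, y_h, …, y₁.

The paths join x_j to y_j for j≤h−2, x_{h−1} to y_h, and x_h to y_{h−1}. Thus the paths are nested, except that the innermost two cross.

**Lemma 6.** If a grid with more than h rows has h(h−1)/2 disjoint arches whose ends occupy disjoint intervals of the top row, then the graph has a K_h minor.

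*Proof.* Number the rows from 0. Run h paths from left to right in rows 1,…,h. One arch lets us exchange the paths in rows i and i+1, as follows.

Take the innermost i+1 paths of the arch, and rename their ends x₁,…,x_{i+1},y_{i+1},…,y₁. For j≤i+1, the path in row j turns up the column of x_j and follows the arch. The path arriving at y_j descends that column to row j and continues to the right. The h paths remain disjoint.

With h(h−1)/2 such exchanges we reverse the order of the paths. Every two of them then lie in adjacent rows at some point, so they form a K_h minor. ∎

Put **N=h⁶**. By the Erdős–Szekeres theorem, two linear orders on N objects agree, or are opposite, on some h³ of them. This is enough for h(h−1)/2 blocks of 2h objects.

## 3. Lifting from an equitable partition

A partition of V(G) is *equitable* if, for any classes c and c′, all vertices of c have the same number of neighbours in c′. The *quotient* Q is the simple graph on the classes, in which distinct classes are adjacent if an edge joins them. A class is *fixed* if it is a singleton, and *loose* otherwise. We identify a fixed class with its vertex.

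The *preimage* of a set of classes is the subgraph induced by their union. A *lift* of a subgraph of Q chooses one vertex in each of its classes and preserves its edges. We use three simple facts.

**(L1)** Every tree in Q has a lift through any prescribed vertex of any of its classes. So the preimage of a connected set containing a class c has at most |c| components. In particular, it is connected if the set contains a fixed class.

**(L2)** The *random lift* of a path starts at a uniform vertex of the first class and repeatedly moves to a uniform neighbour in the next class. It is uniform on every class. If all classes on the path have size at least t, then fewer than t vertices cannot meet all lifts. By Menger's theorem in the layered digraph, there are t disjoint lifts.

**(L3)** Let L₁ and L₂ be disjoint paths in Q. Let R be a path of loose classes from L₁ to L₂ that meets them only at its ends. Then each of the two pairings of the ends of L₁ with the ends of L₂ is realized by two disjoint lifted paths. To see this, take two disjoint lifts of R and extend them along different halves of L₁ and of L₂.

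**Lemma 7** (compare [GNW]). A tree in Q with at most r leaves, all of whose classes have size at least t=4rm, has m disjoint lifts.

*Proof.* Cut the tree at its classes of degree other than two, which we call *key* classes. This gives fewer than 2r paths. Suppose we have j<m disjoint lifts, and let X_c be the j vertices they use in c.

Consider one of the paths, from c to c′, as a layered network with unit vertex capacities. Let g be the current integral flow from X_c to X_{c′}. Let f be t times the law of the random lift, which is also a feasible flow.

Decompose f−g into paths and cycles in the residual network of g. At least t−j units start in c∖X_c, and at most j of these end in X_c. So at least t−2j units run from c∖X_c to c′∖X_{c′}. A residual path from x to y of this kind augments g to j+1 disjoint lifts from X_c∪{x} to X_{c′}∪{y}. Hence there is a coupling of the uniform distributions on c and c′ under which (x,y) allows such an augmentation with probability at least 1−2j/t.

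Glue these couplings along the tree. The total failure probability is at most 4rj/t<1. So we can add one vertex in every key class and augment on all the paths at once. The union consists of j+1 disjoint lifts. ∎

## 4. Small cuts in the quotient give small cuts in the graph

In Sections 4 and 5, G has no K_h minor and Q is its quotient by an arbitrary equitable partition. Classes may be arbitrarily large, so the following statement needs proof.

**Proposition 8.** There is ρ=poly(h) such that, if ℓ classes separate two sets of fixed vertices in Q, then at most ρℓ vertices separate them in G.

*Proof.* Take d from (T1). Choose polynomials t₀, t₁=4d²t₀ and K such that:

- t₀≥6N(1+ln t₁), and Lemma 5 applies to ⌊t₀/5⌋-havens with n=N;
- K≥16N²t₁², and Lemma 5 applies to ⌊K/3⌋-havens with n=4N².

Put ρ=2dK. Suppose that more than ρℓ disjoint paths join the two sets in G. Project them to a flow in Q, cancel directed cycles, and decompose the flow into paths. These paths have fixed ends, their union is acyclic, and each class c lies on at most |c| of them. Some class z lies on more than 2dK of them.

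**Step 1: a second large class.** Let L be the component containing z of the subgraph of Q induced by the classes of size at least t₁.

Suppose there are d paths, disjoint outside L, from L to classes of size less than t₀. We may assume that each meets L only in its first class. By Lemma 7, a minimal tree in L containing these first classes has m=dt₀ disjoint lifts. By (L1), the rest of each path has a preimage with fewer than t₀ components. Each lifted tree is adjacent to one of these components, for each of the d paths. Contracting the trees and the components gives a minor with at most 2m vertices and at least dm edges. This contradicts (T1).

By Menger's theorem, fewer than d classes outside L therefore meet all paths from L to classes of size less than t₀. Follow each flow path from z until its first class of size less than t₀. Some class z′∉L lies on 2K of these subpaths. Keep only the corresponding 2K full flow paths. Between z and z′, all their classes have size at least t₀.

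**Step 2: two narrow routes.** Call a class *heavy* if it lies on more than K kept paths. Scale the kept paths by 1/K and apply integrality of flows. We obtain two directed z–z′ paths that share only heavy classes. Heavy classes have size greater than t₁, and z′∉L. So between some two consecutive common classes a and b, both paths contain a class of size less than t₁.

Call these internally disjoint a–b paths P and P′. Let p and p′ be smallest classes on P and P′. They are internal classes, with sizes in [t₀,t₁).

**Step 3: two havens.** Let G₁ be the preimage of the initial parts, up to a, of the kept paths through a. Let G₂ be the preimage of P[p,b] together with the final parts, from b, of the kept paths through b. By acyclicity, G₁ and G₂ are disjoint. They meet the preimage of P∪P′ only over a and over P[p,b], respectively.

Lift the initial parts randomly. The expected number of lifts through any one vertex is at most 1. So for any vertex set S, one of these more than K lifts meets S with probability at most |S|/K. It starts at a fixed vertex and ends uniformly in a. Therefore:

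(1) One component of G₁−S contains all but a fraction |S|/K of a.

Apply the same argument at b, and then use the random lift of P[p,b]. This gives:

(2) One component of G₂−S contains all but a fraction 2|S|/t₀ of p.

So a has a majority ⌊K/3⌋-haven β₁ in G₁, and p has a majority ⌊t₀/5⌋-haven β₂ in G₂.

**Step 4: two forests.** The random lift of P[a,p] routes the uniform distribution on a to p with congestion 1/|p|. By (T5), there are disjoint connected sets T_x, for x∈p, in the preimage of P[a,p]−a, and a map f:a→p, such that:

- T_x∩p={x};
- each v∈a has a neighbour in T_{f(v)};
- each fibre of f is at most a fraction (1+ln t₁)/|p| of a.

Obtain sets T′_y, for y∈p′, and a map f′ from P′ in the same way.

For i=1,…,N we choose x_i∈p, y_i∈p′ and V_i⊆f⁻¹(x_i)∩f′⁻¹(y_i) with |V_i|=4N. We require that the x_i are distinct and form a free set for β₂, that the y_i are distinct, and that ⋃V_i is free for β₁.

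Choose them greedily. By Lemma 3(b) and (2), all but a fraction 2N/t₀ of p is allowed as the next x_i. So the fraction of v∈a for which f(v) or f′(v) is disallowed is at most 3N(1+ln t₁)/t₀≤1/2. Hence some allowed pair (x_i,y_i) has a common fibre containing a fraction at least 1/(2t₁²) of a. Pick V_i from this fibre one vertex at a time. By Lemma 3(b) and (1), each pick excludes a fraction at most 4N²/K<1/(2t₁²) of a.

**Step 5: arches.** By Lemma 5, G₁ has a 4N²-grid Γ₁ rooted at ⋃V_i, and G₂ has an N-grid Γ₂ rooted at {x₁,…,x_N}.

Scan the top row of Γ₁. Stop as soon as some V_i not yet used has shown four vertices since the last stop, and record those four. Each stop consumes at most three vertices of every other unused set. So we obtain a quadruple in every V_i, and the quadruples occupy disjoint intervals.

Select h³ indices on which this order agrees with, or reverses, the order of the x_i in Γ₂. Form h(h−1)/2 blocks of 2h−3 consecutive selected indices. Each block gives an arch over Γ₁:

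- For the middle index i, join the first and third vertices of its quadruple through T_{x_i}. Join the second and fourth through T′_{y_i}.
- For every other index j, join one vertex of its quadruple to x_j through T_{x_j}. Join these x_j in nested pairs within Γ₂, avoiding all other roots.

The arches are disjoint, so Lemma 6 gives a K_h minor. This is a contradiction. ∎

**Corollary 9.** Let T be a set of more than 6ρθ fixed vertices, where θ≥1. Suppose that whenever |S|≤ρθ, one component of G−S contains all but at most 2|S| vertices of T. Then T has a majority θ-haven in Q.

*Proof.* Otherwise, by (∗) and Proposition 8, at most ρθ vertices separate two parts of T, each of size greater than 2ρθ. Both parts meet the same component, a contradiction. ∎

## 5. Fixed grids and loose grids

**Lemma 10.** Let Γ and Γ′ be disjoint poly(h)-grids in Q. Suppose that every branch set of Γ contains a fixed class, and that all classes of Γ′ are loose. Then Q has a separation (A,B) of order less than N with a row of Γ in A and a row of Γ′ in B.

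*Proof.* Suppose not. Let F be an edge-minimal spanning subgraph of Q that contains both grids and has no such separation. Since the grids are disjoint, F has an edge outside them. Deleting this edge creates such a separation. Adding one end of the edge to the separator gives a separation (A,B) of F of order exactly N, with a row of each grid on its own side.

Apply Lemma 4 on both sides. We get N-subgrids Δ in F[A] and Δ′ in F[B], both rooted at A∩B. By (L1), the preimages of the branch sets of Δ are connected, so they give an N-grid in G.

Select h³ roots whose orders in Δ and Δ′ agree or are opposite, and form blocks of 2h consecutive selected roots. In a block, let c₁,c₂,c₃,c₄ be the middle roots. Join c₁ to c₂, and c₃ to c₄, through the second row of Δ′. That row is loose and connects the two paths. By (L3), G has disjoint lifted paths from c₁ to c₃ and from c₂ to c₄.

Join the other roots of the block in nested pairs through deeper rows of Δ′, and lift these paths arbitrarily. Each block now gives an arch, and Lemma 6 gives a K_h minor. ∎

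The next lemma supplies the disjointness that Lemma 10 needs.

**Lemma 11.** Let W be a poly(h,n)-wall in Q. Let X be a set of fixed classes that meets the interior of every segment. Then there is a set A* of at most ν classes with the following property. For every connected set C of loose classes disjoint from A*, the graph W−C has an n-grid each of whose branch sets meets X.

*Proof.* The graph W−X is a forest, and a fixed vertex is adjacent to every vertex of each neighbouring class. So W has a lift. Apply (T4) to this lift. We get a set A, and a large subwall W₀ of W whose lift W̃₀ is flat in G−A. Let A* be the set of classes that meet A.

Measure distance in W₀ by counting segments. There is an absolute constant c≥5 with the following properties. Suppose u is at distance greater than c from the outer cycle and from v.

(i) If v is also at distance greater than c from the outer cycle, then W₀ has two disjoint paths joining its corners in pairs, one through u and one through v.

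(ii) The graph W₀+uv has two disjoint paths joining diagonally opposite corners.

Indeed, several horizontal paths or several vertical paths of the wall lie between u and v. Say they are horizontal. For (i), the subwalls above and below a middle one are 2-connected, and each contains two corners. For (ii), route one diagonal down one side, along the middle horizontal path, and down the other side. Of the two such routes, choose one that avoids v. The other diagonal uses uv.

Since W₀ is large, it has a subwall W₁, of any polynomial size we need, at distance greater than 10c from the outer cycle and from A*∩W₀. We claim that if C contains a class u of W₁, then all of C∩W₀ lies within distance c of u. The lemma follows, since W₁−C then contains a large subwall, and hence an n-grid in which each branch set contains a segment.

Suppose the claim fails. Follow a path R in C from u until it first reaches a class v of W₀ at distance greater than c from u.

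*Case 1: the distance exceeds 3c.* Start at the copy of v in W̃₀. Lift R backwards to its previous class on W₀, and continue lifting along W₀ towards a nearest fixed class. Stop on first returning to W̃₀, which happens at the latest at that fixed class. The resulting path avoids A and has only its ends in W̃₀. One end is within distance c+2 of u, and the ends are more than c apart. The path lies in the compass, so (ii) contradicts flatness.

*Case 2: the distance is at most 3c.* Take paths L₁ through u and L₂ through v as in (i). Let R′ be a subpath of R from L₁ to L₂ that meets them only at its ends. From each end of R′, follow L_i in both directions to the first fixed class. All classes so traversed are within distance 3c+2 of u. So they, and the classes of R′, avoid A* and the outer cycle.

Apply (L3) to these two subpaths and R′. The lifted paths end at fixed vertices of W̃₀ and lie in the compass. Extend them to the corners along the copies of L₁ and L₂ in W̃₀. One of the two pairings joins diagonally opposite corners, which again contradicts flatness. ∎

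## 6. The rigidity theorem

For Y⊆V(G), let π_Y be the coarsest equitable partition in which every vertex of Y is fixed. It is obtained by individualizing Y and running colour refinement. Let **D(Y)** be its set of fixed vertices. Every equitable partition that fixes Y refines π_Y, so D is monotone.

**Lemma 12.** Let J₀ be the L×L grid with every edge subdivided once. Let ψ:J→J₀ be a surjective homomorphism that maps the neighbourhood of each vertex onto the neighbourhood of its image. Then J has treewidth at least L/2−1.

*Proof.* Suppose J has a rooted tree decomposition with bags B_t of size less than L/2. Call x *good for t* if ψ(x) lies in the main component of J₀−ψ(B_t). Some vertex is good for the root. Choose a deepest node t such that some vertex x that is good for t occurs in the subtree of a child t′.

In J₀−ψ(B_t) there is a path from ψ(x) to the main component of J₀−ψ(B_t∪B_{t′}). Lift it to J, starting at x. The lift avoids B_t, so its end still occurs in the subtree of t′. This end is good for t′ and is not in B_{t′}. That contradicts the choice of t. ∎

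**Theorem 13.** There is λ=poly(h) with the following property. Let G have no K_h minor, and let β be a λ-haven in G. Then there is a set X of at most λ vertices such that the following holds for every Y⊇X, with D=D(Y).

For every W⊆V(G)∖D there is a set S with |S|≤λ such that each component of G[β(S)]−D contains at most half of W.

*Proof.* Choose the following polynomials in h, in order.

- Put s=ρN. Take n>4hs² large enough for the grids in Lemma 10.
- Take θ′ so that θ′-havens control ((ν+1)n)-grids. Take m′>max(6ρθ′,4s).
- Take L>2s so that treewidth L/2−1 forces a wall of the size required by Lemma 11, with at least two interior vertices on each segment.
- Take θ so that θ-havens control ((h+1)L)-grids. Take m>max(6ρθ,m′).
- Put λ=2m+2hL².

**Step 1: choice of X.** Let Z₀ be a free set for β of size m, and let Q₀ be the quotient by π_{Z₀}. By Lemma 3(a) and Corollary 9, Z₀ has a majority θ-haven in Q₀. This haven controls an ((h+1)L)-grid Γ₀.

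Call the branch sets whose two coordinates are multiples of h+1 *nodes*. Join neighbouring nodes by *connectors*, which are paths through the h branch sets between them. Let F be the resulting subgraph of Q₀.

Each connector contains a class of size less than h. To see this, note that it meets h rows or h columns of Γ₀. So fewer than h classes cannot separate it from Z₀, and it has h disjoint paths to Z₀, each meeting it only in the first class. If all its classes had size at least h, it would have h disjoint lifts by (L2). By (L1), the remainders of the h paths have connected preimages, each adjacent to all these lifts. This would give a K_{h,h} minor, and hence a K_h minor.

*Mark* one class of size less than h on each connector. Let X′ be the union of the marked classes, and put X=Z₀∪X′. Then |X|≤λ. We need the following property.

(3) If |S|≤s, then every set of n vertices of X′ meets β(S).

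To prove (3), let E be the set of classes of Q₀ that meet S∪(Z₀∖β(S)). Then |E|≤2s. The n vertices lie in more than 4s² marked classes, and these lie in distinct branch sets of Γ₀. So the class of one such vertex u lies in a row or column that misses E. This class is joined to Z₀ by a path in Q₀−E. A lift of this path from u avoids S and ends in β(S). This proves (3).

**Step 2: a wall with fixed vertices on all segments.** Let Y⊇X, and let Q be the quotient by π_Y. Since π_Y refines π_{Z₀}, each class of Q lies in a class of Q₀. Paths of Q₀ lift to Q from any starting class.

Take the subgraph of Q formed by the classes and edges that lie over F. Contract each component of its part outside X′ to a single vertex. The result J is bipartite, with X′ as one side. By path lifting, it maps to the subdivided L×L grid as in Lemma 12.

So J contains a wall of the size required by Lemma 11, with two interior vertices on each segment. One of any two adjacent vertices lies in X′. Undoing the contractions gives such a wall in Q, with a vertex of X′ inside every segment. Let A* be the set that Lemma 11 provides for this wall.

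**Step 3: a loose grid.** Suppose the conclusion fails for some W. Then W has a majority λ-haven β′ in G−D, and β′(S∖D)⊆β(S) whenever |S|≤λ. Let Z₁ be a free set for β′ of size m′.

For |S|<m′, both Z₀ and Z₁ meet β(S). So there are m′ disjoint paths from Z₀ to Z₁. Shorten each to begin at its last vertex in D, and let T be the set of these first vertices.

Form G′ from G−D by adding each t∈T and joining it to the whole class of its successor on its path. Then G′ is a subgraph of G, and π_Y restricts to an equitable partition of G′. In its quotient Q′, the vertices of T are leaves.

For |S|≤λ, all but at most 2|S| of the shortened paths avoid S and end in β′(S∖D). Hence:

(4) All but at most 2|S| vertices of T lie in one component of G′−S, and this component lies in β(S).

By Corollary 9, T has a majority θ′-haven in Q′. It controls a ((ν+1)n)-grid. Delete the leaves T from its branch sets, and take an n-subgrid Γ′ that avoids A*. All classes of Γ′ are loose, and Γ′ is still controlled.

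**Step 4: contradiction.** By Lemma 11, Q has an n-grid Γ, disjoint from Γ′, each of whose branch sets meets X′. By Lemma 10, there is a separation (A,B) of Q of order less than N with a row of Γ in A and a row of Γ′ in B.

The side A contains n vertices of X′. The side B contains the main component of Γ′, and hence more than m′/2>2s vertices of T. By Proposition 8, a set S of at most s vertices separates these two sets of fixed vertices in G. By (3) and (4), both sets meet the connected set β(S). This is a contradiction. ∎

## 7. Cops and robber with colour refinement

A *position* is a pair (Y,Z), where Y is the set of cops and the robber's territory Z is a component of G−D(Y). Initially Y=∅ and the robber chooses Z. The cops have two moves.

- **Add** a vertex y to Y. The robber then chooses a component of G−D(Y∪{y}) inside Z.
- **Remove** cops, leaving a set Y′⊆Y with N(Z)⊆D(Y′). The territory does not change.

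The cops win when the robber has no component to choose.

**Lemma 14.** In position (Y,Z), let C⊇Z be a connected set that contains a cop. Let Y₀⊆Y satisfy N(C)⊆D(Y₀). Then the cops may reduce Y to Y′=Y₀∪(Y∩C).

*Proof.* Consider the classes of π_{Y′} that meet C. They form a connected set containing a fixed class, so their preimage is connected. It avoids N(C), whose vertices are fixed. Hence C is a union of classes.

Keep these classes and split all other classes into singletons. The result is equitable and fixes Y, so it refines π_Y. Thus D(Y)∩C⊆D(Y′). Finally, N(Z)⊆(D(Y)∩C)∪N(C)⊆D(Y′). ∎

To *retreat to (Y₀,C)* means to add a cop in Z and then apply Lemma 14. Each retreat strictly shrinks the territory.

**Proposition 15.** If G has no K_h minor, then 12λ+9 cops win.

*Proof.* The cops play in rounds. Each round starts with a set Y of at most b=8λ+6 cops.

Suppose first that some S with |S|≤λ leaves at most half of Y in every component of G−S. Add S, and retreat to (S,C), where C is the component of G−S containing the robber. At most b/2+λ+1≤b cops remain, and the round ends.

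Otherwise Y has a majority λ-haven β. Add the set X from Theorem 13, and put D=D(Y∪X). We maintain cops on Y∪X∪W, where W∩D=∅ and |W|≤2λ+2. Start with W=∅. Repeatedly add the set S that Theorem 13 gives for W, and continue as follows.

- If the robber is in a component C≠β(S) of G−S, retreat to (S,C). At most b/2+λ+(2λ+2)+λ+1=b cops remain, and the round ends.
- Otherwise the robber is in a component C of G[β(S)]−D. Retreat to (Y∪X∪(S∖D),C). The new W has size at most λ+|W|/2+1≤2λ+2.

There are never more than b+λ+(2λ+2)+λ+1=12λ+9 cops. The territory keeps shrinking, so the cops win. ∎

## 8. Proof of Theorem 1

Put k=12λ+12, and let x solve L_k(G,H). The game is played on the underlying graph of G, so every cop set has size at most k−3.

### Conditioning

Let σ:Y→V satisfy |Y|≤k−3 and x_σ>0. The matrix M_{uv}=x_{σ+uv}/x_σ is doubly stochastic. Let A_G and A_H be the adjacency matrices of the underlying graphs. Then A_G M=M A_H, because both (u,v) entries equal

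Σ_{u′,v′} (A_G)_{uu′} x_{σ+uv′+u′v} / x_σ.

We now use the standard argument for fractional isomorphisms [Ti, RSU]. The matrix MMᵀ is doubly stochastic and positive semidefinite, and it commutes with A_G. Its powers converge to the matrix that averages over the components of its support. So these components form an equitable partition. This partition fixes Y, and hence fixes D(Y).

Thus each u∈D(Y) has a unique image σ̄(u) with M_{u,σ̄(u)}=1. Any two of these pairs have a positive joint variable, so σ̄ is a partial isomorphism.

The *atoms* in G are the singletons of D(Y) and the components of G−D(Y). Define the atoms of σ in H in the same way, using σ̄(D(Y)). For atoms Z and Z′, put

w(σ,Z,Z′) = Σ_{v∈Z′} x_{σ+uv}, where u∈Z.

**Lemma 16.** The Z×Z′ block of the matrix (x_{σ+uv}) has all row and column sums equal to w(σ,Z,Z′). If this number is positive, then |Z|=|Z′|. For every extension τ of σ with |τ|≤k−2, the same block of (x_{τ+uv}) also has a common row and column sum, which we denote by w(τ,Z,Z′).

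*Proof.* If u,u′∈Z are adjacent, then the numbers x_{τ+uv+u′v′} couple rows u and u′. They are supported on adjacent pairs v,v′ outside σ̄(D(Y)), and such a pair lies in one atom. Since Z is connected, the row sums of the block are constant. The same holds for the column sums.

If x_{σ+uv}>0 with u∈Z and v∈Z′, take τ=σ+uv. Row u and column v of its block both sum to x_τ>0. Hence |Z|=|Z′|. So for every τ the row sums equal the column sums. ∎

If τ extends σ, |τ|≤k−3 and x_τ>0, then τ̄ extends σ̄. So the atoms of τ refine those of σ.

### Rounding

Call a position (Y,Z) *roundable* if, for all σ:Y→V and all atoms Z′ with w(σ,Z,Z′)>0, there is a random bijection f_{σ,Z′}:Z→Z′ such that f_{σ,Z′}∪σ̄ is a partial isomorphism, and

(5) Σ_{σ,Z′} w(σ,Z,Z′) · Pr[e⊆f_{σ,Z′}∪σ̄] = x_e

for every map e whose domain is a vertex or an edge that meets Z. Equation (5) is required only after summing over σ. This is what allows cops to be removed.

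We show that every position from which k−3 cops win is roundable, by induction on the number of moves they need.

**Removing cops.** Suppose the cops move to (Y′,Z). Let w(σ,Z,Z′)>0 and put σ′=σ|Y′. The atom Z′ lies in an atom Z″ of σ′ with w(σ′,Z,Z″)>0. By Lemma 16, |Z″|=|Z|=|Z′|, so Z′=Z″.

Set f_{σ,Z′}=f_{σ′,Z′}. This is compatible with σ̄, because vertices of D(Y)∖D(Y′) have no neighbours in Z and their images have none in Z′. Summing w(σ,Z,Z′) over the extensions σ of σ′ gives w(σ′,Z,Z′). So (5) is inherited from (Y′,Z).

**Adding a cop.** Suppose the cops move to Y⁺=Y∪{y}. Given σ and Z′, choose an extension τ of σ to Y⁺ with probability w(τ,Z,Z′)/w(σ,Z,Z′).

Let Z_i be the new atoms inside Z, and let Z′_j be the atoms of τ inside Z′. By Lemma 16, the matrix with entries

w(τ,Z_i,Z′_j) / w(τ,Z,Z′)

is doubly stochastic. By Birkhoff's theorem there is a random matching of the atoms with these marginals. (Birkhoff's theorem plays a similar role for trees in [HMNXY].) On vertices of D(Y⁺) the matching agrees with τ̄. Every other Z_i gives a position (Y⁺,Z_i) that is roundable by induction, and we use its bijection onto the matched atom.

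Let f_{σ,Z′} be the union of these maps. Each is compatible with τ̄, and distinct components are nonadjacent in both graphs. So f_{σ,Z′}∪σ̄ is a partial isomorphism.

In the sum (5), the choice τ has total weight x_τ. The event that τ is chosen and Z_i is matched to Z′_j has total weight w(τ,Z_i,Z′_j). If the domain of e meets a component Z_i of G−D(Y⁺), then (5) follows from (5) for (Y⁺,Z_i). Otherwise the domain lies in D(Y⁺), and the sum equals

Σ_τ x_τ·[e⊆τ̄] = Σ_τ x_{τ∪e} = x_e.

This completes the induction.

By Proposition 15, all initial positions are roundable. Apply Birkhoff's theorem once more, to the matrix w(∅,Z,Z′) on all initial atoms, and combine the maps as above. The result is a random isomorphism with the required marginals. ∎

## 9. Proof of Corollary 2

**(a)** If (k−1)-dimensional WL does not distinguish G and H, then L_k(G,H) is feasible [AM, GO]. Theorem 1 then gives an isomorphism. For the lower bound, Cai, Fürer and Immerman [CFI] construct n-vertex subcubic graphs of WL dimension Ω(n). They have at most 3n/2 edges, so they exclude K_h for some h=O(√n).

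**(b)** An isomorphism f induces the joining

γ_f((u,v),(u′,v′)) = α(u,u′)·[f(u)=v and f(u′)=v′].

It comes from the solution x_σ=[σ⊆f]. By Theorem 1, every γ obtained from L_k is an average of the γ_f. Each γ_f is extreme, because up to a fixed scaling of coordinates these are 0/1 vectors.

**(c)** By Theorem 1, minimizing the linear cost over L_k gives the minimum cost of an isomorphism. To find one, take the vertices u in turn and add a constraint x_{uv}=1 that preserves the optimum. Lists correspond to costs 0 and 1.

**(d)** If 𝒞 excludes a clique minor, then L_k is the required formulation. Otherwise 𝒞 contains every subcubic graph, since a subcubic minor is a topological minor. We construct a subcubic example with no small formulation.

For i∈[m] and s∈{0,1}, take a path with vertices (i,j,s), j∈[m]. Attach a new neighbour (i,j,s)′ to each of them. For i<j and s,t∈{0,1}, add a vertex [i,j,s,t] adjacent to (i,j,s)′ and (j,i,t)′. Label each vertex by its type and its pair (i,j). This graph is subcubic and has O(m²) vertices.

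Its automorphisms correspond to vectors b∈{0,1}^m, where b_i records whether the two paths with index i are exchanged. The matrix entry for (i,1,0)↦(i,1,1) is b_i. The entry for [i,j,0,0]↦[i,j,1,1] is b_i b_j. So the isomorphism polytope projects onto the correlation polytope, every extended formulation of which has size 2^{Ω(m)} [FMPTW]. ∎
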